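\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\fM}{\mathfrak M}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Radon inversion and the Paley--Wiener conjecture for the Dunkl transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite reflection group and $k$ a multiplicity function with $\re k\ge0$. We prove de Jeu's conjecture that the Dunkl transform identifies the smooth functions supported in a $G$-invariant compact convex set with the Paley--Wiener space of that set. More generally, for every regular complex $k$, we show that the inverse of Dunkl's intertwining operator at a point $x$ depends only on the germ of a function along the convex hull of $Gx$. For $k>0$, we also prove that the measure representing the intertwining operator at $x$ is absolutely continuous on this convex hull and has full support in it.
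\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some notation}
\subsubsection{}
Fix $n\ge2$ and a nonempty reduced root system $R\subset\R^n$, which need not be crystallographic or span $\R^n$. The inner product $\br{\,,}$ is extended bilinearly to $\C^n$. We normalize $\br{\alpha,\alpha}=2$, so the reflection in $\alpha$ is $\sigma_\alpha x=x-\br{\alpha,x}\alpha$. Let $G$ be the group generated by these reflections. Sums and products over $\alpha$ run over a fixed set of positive roots.

For $x\in\R^n$, write $C(x)$ for the convex hull of the orbit $Gx$.

\subsubsection{}
A multiplicity is a $G$-invariant function $k:R\to\C$. Inequalities such as $\re k\ge0$ refer to all of its values. The Dunkl operators \cite{D89} are the commuting operators
\[ T_\xi f(x)=\partial_\xi f(x)+\sum_\alpha k_\alpha\br{\alpha,\xi}\frac{f(x)-f(\sigma_\alpha x)}{\br{\alpha,x}}. \]
Put $w_k(x)=\prod_\alpha|\br{\alpha,x}|^{2k_\alpha}$ and $N=n+2\sum_\alpha k_\alpha$.

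\subsubsection{}
We write $\cS$ for the Schwartz space of $\R^n$, and $\cD(X)$ for the smooth functions on $\R^n$ with compact support contained in $X$. Put $\cD=\cD(\R^n)$.

Throughout, $S$ is a nonempty $G$-invariant compact convex set, with support function $h_S(\eta)=\max_{x\in S}\br{x,\eta}$. Let $\cH_S$ be the Fr\'echet space of entire functions $F$ on $\C^n$ such that
\[ \sup_\lambda\,(1+|\lambda|)^m e^{-h_S(\im\lambda)}|F(\lambda)|<\infty\qquad\text{for all }m. \]
The Euclidean Fourier transform $\hat\varphi(\lambda)=\int\varphi(x)e^{-i\br{x,\lambda}}dx$ maps $\cD(S)$ isomorphically onto $\cH_S$.

\subsection{Subject of this article}
The Dunkl transform $D_k$ is obtained from the Fourier transform by replacing $dx$ with $w_k\,dx$ and the exponentials with the joint eigenfunctions of the $T_\xi$. De Jeu \cite[\S4]{dJ06} conjectured that
\[ D_k:\cD(S)\to\cH_S \]
is an isomorphism for all $G$, all $S$, and all $k$ with $\re k\ge0$. We prove this conjecture.

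We deduce it from a statement that does not require $\re k\ge0$. Whenever Dunkl's intertwining operator $V_k$ exists on polynomials, it extends to an automorphism of $C^\infty(\Omega)$ for every invariant convex open set $\Omega$, and the value of $V_k^{-1}f$ at $x$ is determined by $f$ near $C(x)$.

One step needs information on the support of the measure $\mu_x$ given by $f\mapsto V_kf(x)$. For $k>0$ we show that this support is all of $C(x)$ and that $\mu_x$ is absolutely continuous. The latter property was conjectured by R\"osler and de Jeu \cite{RdJ} for regular $x$.

\subsection{Motivation}
Our treatment of balls follows Wang's inversion of the Radon transform \cite[\S4]{W}. On each $O(n)$-type, that transform is convolution on $\R_{>0}$ with a distribution supported in $(0,1]$. A Mellin transform computation shows that this distribution has an inverse with the same support property, so radial bounds on supports can be read backwards. For functions that are not $O(n)$-finite, Wang shows that supports are governed by convex duality, using Helgason's support theorem \cite{H}.

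The first half of this picture survives for Dunkl operators, with $n$ replaced by $N$. The second half relies on moving balls around by translations, which do not commute with the $T_\xi$. We use multiplication by polynomials instead. The radial inversion supplies compact support, and compact support is what lets polynomials localize. Multiplication by polynomials also occurs in Helgason's proof of his theorem.

De Jeu \cite{dJ06} proved three cases of his conjecture: $S$ a ball; $k$ a positive integer; and $G$ a Weyl group with $k\ge0$ and $S$ the convex hull of an orbit. His proof for balls also reduces to one variable. Thus Corollary~\ref{cor:ball} below is his result, which we rederive by Wang's method. Amri, Anker and Sifi \cite{AAS} went further for crystallographic $R$ and real $k$, by a limit from the trigonometric theory. That theory is unavailable for $H_3$, $H_4$ and most dihedral groups. Geometric versions have also been stated by Trim\`eche; see the discussion in \cite{dJ06,AAS}. That $V_k$ is an automorphism of $C^\infty(\R^n)$ is due to Trim\`eche \cite{T} for $k\ge0$ and to de Jeu \cite{dJ06} for $\re k\ge0$.

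Positivity of $\mu_x$ is R\"osler's theorem \cite{R}. Gallardo and Rejeb \cite{GR} proved that $x\in\supp\mu_x$. The strongest general result on absolute continuity that we know is Langen's \cite{L}, for $k>1/2$ and generic $x$. We know of no earlier proof of either conjecture in full, or of the theorem for all regular $k$.

\subsection{Structure of the article}
In \S\ref{s:rec} we recall the Dunkl kernel and transform, and extend $V_k$ to smooth functions. The measures $\mu_x$ are described in \S\ref{s:mu} (Theorem~\ref{thm:mu}).

Real multiplicities are treated in \S\ref{s:real}. We invert the Radon transform on each harmonic type in Theorem~\ref{thm:conv}, pass from balls to convex sets in \S\ref{ss:convex}, and obtain a formula for $V_k^{-1}$ in \S\ref{ss:inv}.

In \S\ref{s:complex} we continue this formula in $k$. The result for all regular multiplicities is Theorem~\ref{thm:main}, and de Jeu's conjecture is Theorem~\ref{thm:PW}.

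\section{Recollections on the Dunkl transform}\label{s:rec}

\subsection{The operators $W_k$ and $V_k$}
For a polynomial $p$, set
\[ (W_kp)(x)=\sum_{m\ge0}\frac{(T_x^mp)(0)}{m!}. \]
The operator $W_k$ preserves homogeneous degrees, fixes $1$, and satisfies $W_kT_\xi=\partial_\xi W_k$. For fixed $p$, it depends polynomially on $k$. We call $k$ \emph{regular} if $W_k$ is bijective. In that case $V_k:=W_k^{-1}$ is Dunkl's intertwining operator \cite{DJO}.

For $z\in\C$, let $k+z$ denote the multiplicity $\alpha\mapsto k_\alpha+z$. The next lemma is standard.

\begin{lem}\label{lem:reg}
If $\re k\ge0$, then $k$ is regular. For any $k$, the set of $z$ such that $k+z$ is not regular is closed and discrete in $\C$.
\end{lem}
\begin{proof}
Suppose $k$ is not regular, and choose a nonzero homogeneous $p\in\ker W_k$ of least degree $m\ge1$. Then $T_\xi p=0$ for all $\xi$. Applying $\sum_ix_iT_{e_i}$ gives
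\[ mp+\sum_\alpha k_\alpha(1-\sigma_\alpha)p=0. \]
The element $\sum k_\alpha(1-\sigma_\alpha)$ is central in $\C[G]$. In the irreducible representation with character $\chi$, it acts by $\sum k_\alpha e_\alpha$, where $e_\alpha=1-\chi(\sigma_\alpha)/\chi(1)\ge0$. So $\sum k_\alpha e_\alpha=-m$ for some $\chi$. Both claims follow.
\end{proof}

\subsection{The Dunkl kernel}
For regular $k$, put $E_k(x,\lambda)=\sum_m V_k(\br{\cdot,\lambda}^m)(x)/m!$. By \cite{O93,DJO}, this function is holomorphic in $(k,x,\lambda)$ for $k$ regular and $x,\lambda\in\C^n$. It is symmetric in $x$ and $\lambda$, and it satisfies
\[ E_k(0,\lambda)=1,\qquad E_k(tx,\lambda)=E_k(x,t\lambda),\qquad T_\xi E_k(\cdot,\lambda)=\br{\xi,\lambda}E_k(\cdot,\lambda). \]
Taking $\xi=y$ at the point $ty$, we see that the functions $\phi_y(t)=E_k(ty,\lambda)$ satisfy
\begin{equation}\label{eq:ray}
\phi_y'=\br{y,\lambda}\phi_y+\sum_\alpha\frac{k_\alpha}t\,(\phi_{\sigma_\alpha y}-\phi_y).
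\end{equation}
De Jeu \cite{dJ93} used this system to bound $E_k$ when $\re k\ge0$. If one allows a polynomial loss, the sign condition is not needed.

\begin{lem}\label{lem:est}
Let $k$ range over a compact set of regular multiplicities. There are constants $L$ and $C_{a,b}$ such that, for all $x,\lambda\in\C^n$,
\[ |\partial_x^a\partial_\lambda^bE_k(x,\lambda)|\le C_{a,b}(1+|x|)^{L+|b|}(1+|\lambda|)^{L+|a|}\,e^{M},\qquad M:=\max_{g\in G}\re\br{gx,\lambda}. \]
\end{lem}
\begin{proof}
Choose $L\ge2\sum|k_\alpha|$, and let $u(t)$ be the Euclidean norm of the vector $(\phi_{gx}(t))_{g\in G}$. By \eqref{eq:ray}, we have $(u^2)'\le2(M+L/t)u^2$.

Put $t_0=(1+|x||\lambda|)^{-1}$. By homogeneity, each $\phi_{gx}(t_0)$ is a value of $E_k$ on the product of the two unit balls, so $u(t_0)$ is uniformly bounded. Since $|t_0M|\le1$, integrating from $t_0$ to $1$ gives $u(1)\le Ct_0^{-L}e^M$. This is the case $a=b=0$.

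For derivatives, apply Cauchy's inequalities with radius $(1+|\lambda|)^{-1}$ in $x$ and radius $(1+|x|)^{-1}$ in $\lambda$. On this polydisc $M$ varies by a bounded amount.
\end{proof}

\subsection{Hull-local operators}\label{ss:local}
Call a continuous linear operator $U:\cD\to C^\infty(\R^n)$ \emph{hull-local} if $Uf(x)=0$ whenever $f$ vanishes near $C(x)$. Call an open set $\Omega$ \emph{saturated} if $C(x)\subset\Omega$ for all $x\in\Omega$. Invariant convex open sets are saturated.

A hull-local operator acts on $C^\infty(\Omega)$ for every saturated $\Omega$. Namely, we put $Uf(x)=U(\chi f)(x)$, where $\chi\in\cD(\Omega)$ equals $1$ near $C(x)$. One cutoff serves for all $x$ in a given compact subset of $\Omega$, so this action is continuous.

\subsubsection{}
Let $k$ be regular and $x\in\R^n$. By Lemma~\ref{lem:est} and the Paley--Wiener--Schwartz theorem, $E_k(x,-i\lambda)$ is the Fourier transform of a distribution $\mu_x$ supported in $C(x)$. For $\psi\in\cD$, set
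\begin{equation}\label{eq:V}
V_k\psi(x):=\br{\mu_x,\psi}=(2\pi)^{-n}\int\hat\psi(\lambda)E_k(x,i\lambda)\,d\lambda.
\end{equation}
Lemma~\ref{lem:est} shows that this is a hull-local operator. Its extension to $C^\infty(\R^n)$ sends $e^{\br{\cdot,\lambda}}$ to $E_k(\cdot,\lambda)$. Expanding in $\lambda$, we see that it agrees with the earlier $V_k$ on polynomials.

\subsection{The Dunkl transform}
Let $\re k\ge0$. For $f\in\cS$, define
\[ D_kf(\lambda)=\int f(x)E_k(x,-i\lambda)w_k(x)\,dx. \]
We use the following results of \cite{dJ93}. The number $c_k=\int e^{-|x|^2/2}w_k\,dx$ is nonzero. The operator $D_k$ is an automorphism of $\cS$, with inverse
\begin{equation}\label{eq:inv}
D_k^{-1}F(x)=c_k^{-2}\int F(\lambda)E_k(x,i\lambda)w_k(\lambda)\,d\lambda.
\end{equation}
Moreover,
\begin{equation}\label{eq:twine}
D_k(T_\xi f)=i\br{\xi,\lambda}D_kf,\qquad D_k(\br{\xi,x}f)=iT_\xi D_kf.
\end{equation}

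Following \cite{T,BO}, define the Radon transform of $f\in\cS$ by
\[ \cR f(\omega,t)=\frac1{2\pi}\int_\R D_kf(r\omega)e^{irt}dr,\qquad \omega\in S^{n-1},\ t\in\R. \]
For $k=0$ this is the integral of $f$ over the hyperplane $\br{\omega,x}=t$.

\section{The measures $\mu_x$}\label{s:mu}
In this section $k$ is real and $k>0$. The case $k\ge0$ reduces to this one by discarding the roots with $k_\alpha=0$ and shrinking $G$ accordingly.

\subsection{Statement}
\begin{thm}\label{thm:mu}
For every $x\in\R^n$, the distribution $\mu_x$ is a probability measure with support $C(x)$. It is absolutely continuous with respect to Lebesgue measure on the affine hull of $Gx$.
\end{thm}

If $R$ spans $\R^n$ and $x$ lies on no reflecting hyperplane, then this affine hull is $\R^n$. So the theorem contains the conjecture of \cite{RdJ}.

\subsection{A formula for $\mu_x$}
Let $(Y_t)_{0<t\le1}$ be the Markov chain on the finite set $Gx$ that starts at $Y_1=x$, runs with \emph{decreasing} $t$, and jumps from $y$ to $\sigma_\alpha y$ at rate $k_\alpha/t$. Put
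\[ Z=\int_0^1Y_t\,dt\in C(x). \]
Occupation laws of chains with rates of order $1/t$ have been studied in probability; see \cite{DS}.

\begin{lem}\label{lem:FK}
The law of $Z$ is $\mu_x$.
\end{lem}
\begin{proof}
The sum in \eqref{eq:ray} is the generator of the chain applied to $y\mapsto\phi_y(t)$. On $[\delta,1]$ the rates are bounded, and the Feynman--Kac formula for finite chains gives
\[ E_k(x,\lambda)=\mathbb E\Big[\exp\Big(\int_\delta^1\br{Y_t,\lambda}\,dt\Big)E_k(\delta Y_\delta,\lambda)\Big]. \]
Letting $\delta\to0$, we get $E_k(x,\lambda)=\mathbb E\,e^{\br{Z,\lambda}}$ by bounded convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mu}]
We use only two facts: the possible jumps connect $Gx$, and their rates lie between $c/t$ and $C/t$ for positive constants $c,C$.

Let $y_0=x,y_1,\dots,y_J$ be a sequence in which each term arises from the previous one by a nontrivial jump. Consider the event that these are exactly the successive states of the chain on $[\delta,1]$. On this event, the jump times have a positive density on the simplex $1>t_1>\dots>t_J>\delta$, and
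\begin{equation}\label{eq:path}
\int_\delta^1Y_t\,dt=x-\delta y_J+\sum_{j=1}^Jt_j(y_j-y_{j-1}).
\end{equation}

Call the sequence \emph{full} if it visits every point of $Gx$. For a full sequence, the holding times can be chosen to distribute the total time $1-\delta$ among the points of $Gx$ in any positive proportions. The remaining integral over $(0,\delta)$ has norm at most $\delta|x|$. Since $\delta$ is arbitrary, every neighborhood of every point of $C(x)$ contains $Z$ with positive probability. This determines the support.

For a full sequence, the vectors $y_j-y_{j-1}$ span the direction space $P$ of the affine hull of $Gx$. Hence, conditionally on the event, \eqref{eq:path} is absolutely continuous on a coset of $P$. By the Markov property it is conditionally independent of $\int_0^\delta Y_t\,dt$. So the conditional law of $Z$ is absolutely continuous on $x+P$.

On each interval $[e^{-m-1},e^{-m}]$, the chain visits all of $Gx$ with conditional probability bounded below, uniformly in $m$ and in the starting state. Therefore the probability that the sequence on $[\delta,1]$ is full tends to $1$ as $\delta\to0$. It follows that every Lebesgue null subset of $x+P$ is $\mu_x$-null.
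\end{proof}

\begin{rem}
The same proof applies to Opdam's hypergeometric function $G_\lambda$ for an integral root system \cite{O95}. This is the analytic function with $G_\lambda(0)=1$ and
\[ \partial_\xi G_\lambda+\sum_\alpha k_\alpha\br{\alpha,\xi}\frac{G_\lambda-G_\lambda\circ\sigma_\alpha}{1-e^{-\alpha}}=\br{\lambda+\rho,\xi}G_\lambda,\qquad\rho=\tfrac12\sum_\alpha k_\alpha\alpha. \]
Along rays it satisfies \eqref{eq:ray}, with $\lambda+\rho$ in place of $\lambda$ and with rates $k_\alpha\br{\alpha,y}/(1-e^{-t\br{\alpha,y}})$ for $\br{\alpha,y}\ne0$. These rates again lie between $c/t$ and $C/t$. Thus $\lambda\mapsto G_\lambda(x)$ is the Laplace transform of a positive measure with support $C(x)$, absolutely continuous on the affine hull of $Gx$. Positivity of $G_\lambda(x)$ for real $\lambda$ is due to Schapira \cite{Sch}. We do not use this remark later.
\end{rem}

\section{$k$ real}\label{s:real}
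In this section $k$ is real and $k\ge1$, so that $N>3$. This range is enough for the analytic continuation in \S\ref{s:complex}. Our goal is Theorem~\ref{thm:real} and the inversion formula that it yields.

\subsection{Spherical harmonics}
Let $H^j$ be the space of homogeneous polynomials of degree $j$ annihilated by $\sum_iT_{e_i}^2$. Let $d\omega$ be surface measure on $S^{n-1}$. On $(-1,1)$, set
\begin{equation}\label{eq:rod}
p_j(t)=\frac{\Gamma(\frac{N-1}2)}{2^j\,\Gamma(j+\frac{N-1}2)}\Big(-\frac d{dt}\Big)^j(1-t^2)^{j+\frac{N-3}2}.
\end{equation}
By Rodrigues' formula, $p_j$ is $(1-t^2)^{(N-3)/2}$ times the Gegenbauer polynomial of degree $j$ and index $\frac{N-2}2$, normalized to equal $1$ at $t=1$.

\begin{thm}[{\cite{DX,X}}]\label{thm:FH}
(i) On $S^{n-1}$, every polynomial agrees with a finite sum of elements of the spaces $H^j$.

(ii) There is a constant $\kappa>0$ such that, for $Y\in H^j$, $x\in S^{n-1}$ and $r\in\R$,
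\[ \int_{S^{n-1}}E_k(x,-ir\omega)Y(\omega)w_k(\omega)\,d\omega=\kappa\,Y(x)\int_{-1}^1e^{-irt}p_j(t)\,dt. \]
\end{thm}

Part (ii) is Xu's Funk--Hecke formula applied to the function $e^{-irt}$.

\subsection{The Radon transform as a convolution}
We take convolutions on $\R_{>0}$ with respect to $dt/t$, and write $\fM g(s)=\int_0^\infty g(t)t^s\,dt/t$ for the Mellin transform.

We use the Paley--Wiener theorem for the Laplace transform in the following form. A function holomorphic on a right half-plane and bounded there by $C|s|^m\rho^{\re s}$ is the Mellin transform of a unique distribution supported in $(0,\rho]$. Let $A$ be the convolution algebra of the distributions obtained in this way with $\rho=1$.

For $f\in\cS$, $Y\in H^j$ and $t>0$, put
\[ a_Y(t)=t^{N-1}\int_{S^{n-1}}f(t\omega)Y(\omega)w_k(\omega)\,d\omega,\qquad
b_Y(t)=\int_{S^{n-1}}\cR f(\omega,t)Y(\omega)w_k(\omega)\,d\omega. \]
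Let $\alpha_j$ be the function equal to $\kappa p_j$ on $(0,1)$ and to zero on $[1,\infty)$.

\begin{thm}\label{thm:conv}
One has $b_Y=\alpha_j*a_Y$. For $\re s>j$,
\begin{equation}\label{eq:mellin}
\fM\alpha_j(s)=\frac{\kappa\,\Gamma(\frac{N-1}2)}{2^{j+1}}\,(s-1)\cdots(s-j)\,\frac{\Gamma(\frac{s-j}2)}{\Gamma(\frac{s+j+N-1}2)}.
\end{equation}
The element $\alpha_j$ has an inverse $\beta_j\in A$, and $a_Y=\beta_j*b_Y$.
\end{thm}
\begin{proof}
Write the integral defining $D_kf$ in polar coordinates and apply Theorem~\ref{thm:FH}(ii). This gives
\begin{align*}
\int_{S^{n-1}}D_kf(r\omega)Y(\omega)w_k(\omega)\,d\omega
&=\kappa\int_0^\infty a_Y(\rho)\int_{-1}^1e^{-ir\rho\tau}p_j(\tau)\,d\tau\,d\rho\\
&=\int_\R e^{-irt}\Big(\kappa\int_{|t|}^\infty p_j(t/\rho)\,a_Y(\rho)\,\frac{d\rho}\rho\Big)dt.
\end{align*}
The expression in parentheses is continuous and integrable in $t$. Fourier inversion now yields $b_Y=\alpha_j*a_Y$.

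To compute $\fM\alpha_j$, insert \eqref{eq:rod} and integrate by parts $j$ times. There are no boundary terms when $\re s>j$. What remains is a Beta integral, and we obtain \eqref{eq:mellin}.

The right side of \eqref{eq:mellin} has no zeros for $\re s\ge j+1$. By Stirling's formula, its reciprocal is $O(|s|^{(N-1)/2})$ there. This reciprocal is therefore the Mellin transform of an element $\beta_j\in A$. Both $a_Y$ and $b_Y$ are bounded and decrease rapidly at infinity, so $\fM a_Y=\fM\beta_j\cdot\fM b_Y$ on this half-plane.
\end{proof}

\begin{cor}\label{cor:ball}
Let $B$ be the closed ball of radius $\rho$ about the origin. If $f\in\cS$ and $D_kf\in\cH_B$, then $\supp f\subset B$.
\end{cor}
\begin{proof}
By the Paley--Wiener theorem in one variable, $\cR f(\omega,t)=0$ for $t>\rho$. Hence $|\fM b_Y(s)|\le C\rho^{\re s}$ for $\re s\ge1$. Theorem~\ref{thm:conv} gives
\[ |\fM a_Y(s)|\le C'|s|^{(N-1)/2}\rho^{\re s}\qquad(\re s\ge j+1), \]
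so $a_Y$ is supported in $(0,\rho]$. By Theorem~\ref{thm:FH}(i), for each $t>\rho$ the function $f(t\omega)w_k(\omega)$ on the sphere is orthogonal to all polynomials. Thus it vanishes.
\end{proof}

\subsection{From balls to convex sets}\label{ss:convex}

\begin{thm}\label{thm:real}
If $f\in\cS$ and $D_kf\in\cH_S$, then $\supp f\subset S$.
\end{thm}

\begin{lem}\label{lem:stable}
The operators $T_\xi$ preserve $\cH_S$.
\end{lem}
\begin{proof}
Since $h_S$ is Lipschitz, Cauchy's inequalities show that $\partial_\xi$ preserves $\cH_S$. Let $F\in\cH_S$ and consider the entire function $(F(\lambda)-F(\sigma_\alpha\lambda))/\br{\alpha,\lambda}$.

Where $|\br{\alpha,\lambda}|\ge1$, it satisfies the required bounds because $h_S$ is $G$-invariant. Elsewhere, write it as $\int_0^1\partial_\alpha F(\lambda-t\br{\alpha,\lambda}\alpha)\,dt$. This involves only points within distance $\sqrt2$ of $\lambda$, so the bounds hold there too.
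\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
The set $S$ lies in a ball, so $f$ has compact support by Corollary~\ref{cor:ball}.

Let $p$ be a polynomial. By \eqref{eq:twine} and Lemma~\ref{lem:stable}, we have $D_k(pf)\in\cH_S$. Hence $D_k(pf)=\hat\varphi_p$ for some $\varphi_p\in\cD(S)$. For $\psi\in\cD(\R^n\setminus S)$, formula \eqref{eq:V} gives
\[ \int p\,f\,(V_k\psi)\,w_k\,dx=(2\pi)^{-n}\int\hat\psi(\lambda)\hat\varphi_p(-\lambda)\,d\lambda=\int\psi\,\varphi_p\,dx=0. \]
Thus the compactly supported continuous function $f\,(V_k\psi)\,w_k$ is orthogonal to all polynomials. By the Weierstrass theorem it is zero.

Suppose that $f(x)w_k(x)\ne0$. Then $\br{\mu_x,\psi}=0$ for every $\psi\in\cD(\R^n\setminus S)$, which means that $\supp\mu_x\subset S$. By Theorem~\ref{thm:mu}, we get $x\in S$. Since $w_k$ is nonzero on a dense set, $f$ vanishes outside $S$.
\end{proof}

\subsection{The inversion formula}\label{ss:inv}
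Define a continuous operator $U_k:\cD\to C^\infty(\R^n)$ by
\begin{equation}\label{eq:U}
U_kf(x)=c_k^{-2}\int D_kf(\lambda)\,e^{i\br{x,\lambda}}w_k(\lambda)\,d\lambda.
\end{equation}

\begin{prop}\label{prop:U}
If $f\in\cD$ agrees with a polynomial $p$ near $C(x)$, then
\begin{equation}\label{eq:star}
U_kf(x)=W_kp(x).
\end{equation}
\end{prop}
\begin{proof}
First let $p=0$. Choose $\varepsilon>0$ such that $f$ vanishes on the closed $\varepsilon$-neighborhood $S$ of $C(x)$. This set is invariant and convex. For $\varphi\in\cD(S)$, Fubini's theorem and \eqref{eq:inv} give
\[ \int(U_kf)\,\varphi\,dy=c_k^{-2}\int D_kf(\lambda)\hat\varphi(-\lambda)w_k(\lambda)\,d\lambda=\int f\,(D_k^{-1}\hat\varphi)\,w_k\,dy. \]
The last integral is zero by Theorem~\ref{thm:real}. So $U_kf$ vanishes on the interior of $S$, and in particular at $x$. Thus $U_k$ is hull-local and acts on $C^\infty(\R^n)$.

By \eqref{eq:twine} and \eqref{eq:inv}, we have $\partial_\xi U_kf=U_kT_\xi f$ and $U_kf(0)=f(0)$ for $f\in\cD$. By density, these identities hold for all $f\in C^\infty(\R^n)$. For a polynomial $p$, they show that all derivatives of $U_kp$ of high order vanish, and that its Taylor series at $0$ is $W_kp$. Hence $U_kp=W_kp$, and \eqref{eq:star} follows from hull-locality.
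\end{proof}

\section{$k$ complex}\label{s:complex}
We now remove the assumptions on $k$. We first state the results. They are proved in \S\ref{ss:pfmain} and \S\ref{ss:pfPW}.

\subsection{Paley--Wiener theorems}

\begin{thm}\label{thm:main}
For every complex multiplicity $k$, there is a hull-local operator that agrees with $W_k$ on polynomials. If $k$ is regular, then this operator is inverse to $V_k$ on $C^\infty(\Omega)$ for every saturated open set $\Omega$.
\end{thm}

We denote this operator again by $W_k$. Regularity is necessary for its invertibility, since otherwise it annihilates a nonzero polynomial.

\begin{cor}\label{cor:dist}
Let $k$ be regular. The map $u\mapsto\br{u,E_k(\cdot,-i\lambda)}$ is a bijection from the distributions supported in $S$ onto the entire functions $F$ satisfying
\[ |F(\lambda)|\le C(1+|\lambda|)^me^{h_S(\im\lambda)}\qquad\text{for some }C,m. \]
\end{cor}
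\begin{proof}
The map is the transpose of $V_k$ followed by the Fourier transform. If $\psi$ vanishes on the $\varepsilon$-neighborhood of $S$, then so do $V_k\psi$ and $W_k\psi$, because that neighborhood is saturated. Hence the transposes of $V_k$ and $W_k$ are mutually inverse on distributions supported in $S$. Now apply the Paley--Wiener--Schwartz theorem.
\end{proof}

\begin{thm}\label{thm:PW}
If $\re k\ge0$, then $D_k:\cD(S)\to\cH_S$ is an isomorphism of Fr\'echet spaces.
\end{thm}

\subsection{Continuation of the weight}
The following lemma is a special case of the theorem of Bernstein--Gelfand and Atiyah on complex powers \cite{At}. We include the elementary proof available for root systems.

\begin{lem}\label{lem:w}
For any multiplicity $k_0$, the map $z\mapsto w_{k_0+z}$, defined for $\re z\gg0$, extends to a meromorphic function on $\C$ with values in tempered distributions.
\end{lem}
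\begin{proof}
On a Weyl chamber, take as coordinates the values $y_1,\dots,y_r$ of its simple roots, together with coordinates $x'$ on $R^\perp$. Subdivide the chamber according to the order of the $y_i$. On the piece $y_1\ge\dots\ge y_r>0$, substitute $y_i=u_1\cdots u_i$, where $u_1>0$ and $0<u_2,\dots,u_r\le1$.

Each root that is positive on the chamber is a nonnegative combination of the $y_i$. So it equals some $u_1\cdots u_i$ times a polynomial in $u_2,\dots,u_r$ that is positive on the closed cube. The contribution of this piece to $\br{w_{k_0+z},f}$ therefore has the form
\[ \int\prod_iu_i^{e_i(z)}\;h(z,u_2,\dots,u_r)\,f\;du\,dx'. \]
Here each $e_i$ is affine with positive slope, and $h$ is entire in $z$ and smooth on the closed cube. The function $f$ and its derivatives decrease rapidly in $(u_1,x')$.

Repeated integration by parts in the $u_i$ raises the exponents and gives the continuation. Poles occur only where some $e_i(z)$ is a negative integer. On a compact set without poles, the result is bounded by a single Schwartz seminorm of $f$.
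\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:pfmain}
Fix $k_0$. We let $k$ vary in one of two connected parameter sets. The first is
\[ X_1=\{k\mid\re k>0\}. \]
The second, $X_2$, is the line $\{k_0+z\}$ with three sets removed: the non-regular multiplicities, the poles of $w_k$, and the zeros of $c_k=\br{w_k,e^{-|x|^2/2}}$. These sets are discrete, by Lemmas~\ref{lem:reg} and \ref{lem:w} and because $c_k\ne0$ for $\re z\gg0$. In particular, $X_2$ contains a right half-plane lying in $X_1$.

For $k$ in either set and $f\in\cD$, define
\[ D_kf(\lambda)=\br{w_k,\,f\,E_k(\cdot,-i\lambda)},\qquad U_kf(x)=c_k^{-2}\br{w_k,\,(D_kf)\,e^{i\br{x,\cdot}}}. \]
The next lemma shows that the second formula makes sense. It extends \eqref{eq:U}.

\begin{lem}\label{lem:hol}
On $X_1$ and on $X_2$, the maps $D_k:\cD\to\cS$ and $U_k:\cD\to C^\infty(\R^n)$ are continuous, locally uniformly in $k$, and depend holomorphically on $k$.
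\end{lem}
\begin{proof}
Let $k$ range over a compact set, on which $w_k$ has order at most $q$. Let $f$ be supported in a fixed ball about $0$. By Lemma~\ref{lem:est}, for real $\lambda$,
\begin{equation}\label{eq:poly}
|\partial^bD_kf(\lambda)|\le C_b\,\|f\|_{C^q}(1+|\lambda|)^{L+q}.
\end{equation}
The exponent does not depend on $b$.

The function $D_kf(\lambda)$ is holomorphic in $k$. So the first identity in \eqref{eq:twine}, known on $X_1$, also holds on $X_2$. The operators $T_\xi$ act continuously on smooth functions supported in our ball. Applying \eqref{eq:poly} to $T^af$ therefore bounds $\partial^b(\lambda^aD_kf)$ by $(1+|\lambda|)^{L+q}$ times a seminorm of $f$. By induction on $|b|$, the same is true of $\lambda^a\partial^bD_kf$. Since $a$ is arbitrary, every Schwartz seminorm of $D_kf$ is bounded by a seminorm of $f$, uniformly in $k$.

A locally bounded family in $\cS$ that is pointwise holomorphic is holomorphic in $\cS$. The claims about $U_k$ follow because $w_k$ is a holomorphic family of tempered distributions.
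\end{proof}

Fix $f$, $p$ and $x$ as in Proposition~\ref{prop:U}. Both sides of \eqref{eq:star} are holomorphic in $k$, and they agree for real $k\ge1$. Hence they agree on $X_1$, and then on $X_2$.

The point $k_0$ itself may have been removed from $X_2$. Choose $\varepsilon>0$ such that the circle $\{k_0+z:|z|=\varepsilon\}$ lies in $X_2$, and put
\[ Uf=\frac1{2\pi i}\oint_{|z|=\varepsilon}U_{k_0+z}f\;\frac{dz}z. \]
By Lemma~\ref{lem:hol}, this is a continuous operator $\cD\to C^\infty(\R^n)$. Since $W_{k_0+z}\,p(x)$ is a polynomial in $z$, Cauchy's formula shows that $Uf(x)=W_{k_0}p(x)$ whenever $f=p$ near $C(x)$. Taking $p=0$, we see that $U$ is hull-local. Taking $p$ arbitrary, we see that $U$ agrees with $W_{k_0}$ on polynomials.

Finally, let $k_0$ be regular and $\Omega$ saturated. The operators $U$ and $V_{k_0}$ are continuous on $C^\infty(\Omega)$ by \S\ref{ss:local}, and they are mutually inverse on polynomials. Polynomials are dense in $C^\infty(\Omega)$, so the theorem follows. \qed

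\subsection{Proof of Theorem~\ref{thm:PW}}\label{ss:pfPW}
Let $f\in\cD(S)$. Then $D_kf$ is entire, and Lemma~\ref{lem:est} gives
\[ |D_kf(\lambda)|\le C\|f\|_\infty(1+|\lambda|)^Le^{h_S(\im\lambda)}. \]
The operators $T_\xi$ preserve $\cD(S)$. Applying this bound to $T^af$ and using \eqref{eq:twine}, we find that $D_k$ maps $\cD(S)$ continuously into $\cH_S$. It is injective by \eqref{eq:inv}.

Now let $F\in\cH_S$. Its restriction to $\R^n$ is a Schwartz function, so $f:=D_k^{-1}F$ lies in $\cS$. By Corollary~\ref{cor:dist}, there is a distribution $u$ supported in $S$ with $\br{u,E_k(\cdot,-i\lambda)}=F(\lambda)$.

For $\psi\in\cD$, formula \eqref{eq:inv} writes $\psi$ as an integral of the functions $E_k(\cdot,i\lambda)$. By Lemma~\ref{lem:est}, this integral converges in $C^\infty(\R^n)$. Therefore
\[ \br{u,\psi}=c_k^{-2}\int D_k\psi(\lambda)F(-\lambda)w_k(\lambda)\,d\lambda=\int f\,\psi\,w_k\,dx, \]
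where the second equality follows from Fubini's theorem. Thus $fw_k=u$ is supported in $S$, and $f\in\cD(S)$. The open mapping theorem completes the proof. \qed

\subsection{Two consequences}
The first consequence is Helgason's support theorem for the Dunkl--Radon transform.

\begin{cor}
Let $\re k\ge0$ and $f\in\cS$. If $\cR f(\omega,t)=0$ whenever $t>h_S(\omega)$, then $\supp f\subset S$.
\end{cor}
\begin{proof}
Write $D_kf=\hat\varphi$ with $\varphi\in\cS$. Then $\cR f$ is the classical Radon transform of $\varphi$. So the integral of $\varphi$ over every hyperplane disjoint from $S$ is zero. By \cite[Corollary 2.8]{H}, we have $\varphi\in\cD(S)$. Hence $D_kf\in\cH_S$, and Theorem~\ref{thm:PW} applies.
\end{proof}

The second is global solvability on convex domains.

\begin{cor}
Let $k$ be regular, $\Omega$ an invariant convex open set, and $p$ a nonzero polynomial. Then $p(T):C^\infty(\Omega)\to C^\infty(\Omega)$ is surjective.
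\end{cor}
\begin{proof}
By density of polynomials, $p(T)=V_k\,p(\partial)\,W_k$ on $C^\infty(\Omega)$. The outer factors are bijective by Theorem~\ref{thm:main}. The middle one is surjective by Malgrange's theorem on constant coefficient operators in convex open sets.
\end{proof}

\end{document}
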